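\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\codim}{codim}
\newcommand{\ct}{c_{\mathrm{tame}}}
\newcommand{\cw}{c_{\mathrm{wild}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Aff}{\mathbf{A}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
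\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Base change of N\'eron lattices and the Swan conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an abelian variety $A$ over a discretely valued field with perfect residue field, we compare Chai's base change conductor $c(A)$ with the conductor of the $\ell$-adic Tate module, with no hypothesis on the reduction or on the ramification. We prove that the wild part of $c(A)$ is at most one quarter of the Swan conductor, which is best possible, and at least one ninth of the largest slope. Consequently $c(A)$ is at most half of the Artin conductor, and its wild part vanishes only when $A$ is tamely ramified. The upper bound comes from a semicontinuity theorem for $c(A)$ in families of extensions of the ground field. We then bound the difference between the Faltings height and the stable height by half the logarithm of the conductor, and we estimate how far the canonical de Rham lattice of a curve can move under base change.
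\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a complete discrete valuation ring with fraction field $K$ and algebraically closed residue field $k$ of characteristic $p>0$, and let $A$ be an abelian variety over $K$. The Lie algebra of the N\'eron model is a lattice in $\Lie A$. This lattice grows under ramified extension of $K$ until $A$ has semiabelian reduction, and its total growth is Chai's \emph{base change conductor} $c(A)$ \cite{Chai}. Halle and Nicaise \cite{HNbook} write $c(A)=\ct(A)+\cw(A)$, where $\ct(A)$ is the growth that can be achieved by tame extensions. The classical measure of bad reduction is instead the Artin conductor of the $\ell$-adic Tate module,
\[
\Art(A)=2u+t+\Sw(A),
\]
where $u$ and $t$ are the unipotent and toric ranks of the reduction and $\Sw(A)$ is the Swan conductor. Our aim is to compare these two invariants for \emph{every} abelian variety.

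Our main results are Theorems \ref{upper} and \ref{lower}. Writing $\beta(A)$ for the largest slope (upper ramification break) of the Tate module, they give
\begin{equation}\label{main}
\tfrac19\,\beta(A)\ \le\ \cw(A)\ \le\ \tfrac14\,\Sw(A),
\end{equation}
and hence
\begin{equation}\label{main2}
c(A)\ \le\ u+\tfrac14\Sw(A)\ \le\ \tfrac12\Art(A).
\end{equation}
The upper bound in \eqref{main} is attained for every $p$ (Example \ref{sharp}). It holds more generally for semiabelian varieties, and it has a version for the growth along any given finite separable extension. The lower bound shows that $\cw(A)=0$ if and only if $A$ is tamely ramified. Eriksson, Halle and Nicaise \cite[\S3.2]{EHN} record this as unknown even for Jacobians.

Our starting point is the work of Cais \cite{Cais}, who attaches a canonical lattice in $H^1_{\mathrm{dR}}$ to a curve with an admissible model, and asks how this lattice changes under extension of $K$. He bounds the change by the efficient conductor. Liu and Saito \cite{LS} bound the latter by the Artin conductor when the closed fiber of a regular model is not a multiple fiber. For the Jacobian $J$ of a curve of index one, these results yield $c(J)\le\Art(J)$. The argument rests on Bloch's conductor formula for arithmetic surfaces, and so is confined to curves. The question for general $A$ is of arithmetic interest, because $c(A)$ is the local term in the difference between the Faltings height and the stable height.

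Exact formulas are available in some cases. Chai--Yu and de Shalit \cite{CY} proved that the base change conductor of a torus is half of its Artin conductor. For abelian varieties with potentially ordinary reduction, Chai \cite{Chai} proved $c(A)\le\frac12\Art(A)$ (see \cite[Remark 3.2]{Lu}), and Chai and Kappen \cite{CK} obtained a formula. Eriksson, Halle and Nicaise \cite{EHN} found that $\cw=\frac14\Sw$ for curves with potentially good reduction whose quotient model has only weak wild quotient singularities. Outside such cases $c(A)$ is not determined by the $\ell$-adic representation (Example \ref{super}). The general bound that we know of is Lu's \cite[Proposition 3.1]{Lu}: $c(A)$ is at most $\dim A$ times the valuation of the discriminant of a Galois extension over which $A$ has semiabelian reduction. The content of the upper bound in \eqref{main} is that the value $\frac14\Sw$ found in the special cases is the maximum in general.

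Here is the idea of the proof. Rather than deforming $A$, we deform the extension of $K$. Let $f$ be an Eisenstein polynomial of degree $q$ defining a wild Galois extension $F/K$, and let $N$ be large and prime to $p$. The polynomial
\[
z^N+f(\tau z)
\]
defines the algebra $F\times K^{N-q}$ when $\tau$ is a unit, and the \emph{tame} extension of degree $N$ when $\tau=0$. We prove that the base change conductor can only drop in such a degeneration, by expressing it as the dimension of a jet scheme. This bounds the growth of the N\'eron lattice along a wild extension in terms of its growth along tame ones. The latter is governed by Edixhoven's jumps \cite{Ed}, which average at most $\frac12$ after a suitable tame extension. Integrating along the ramification filtration produces $\frac14\Sw(A)$. The semicontinuity statement is an analogue of the Deligne--Laumon theorem for Swan conductors \cite{La}. The interpretation of $c(A)$ as a dimension is due to Cluckers, Loeser and Nicaise \cite{CLN}.

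We fix notation in \S\ref{cond} and treat tame extensions in \S\ref{tame}. There we also show that $1$ is never a jump, a point left open in \cite[\S2.1]{OV}. Semicontinuity is proved in \S\ref{jets}, the upper bound in \S\ref{swan}, and the lower bound, by a different method, in \S\ref{low}. In \S\ref{appl} we return to heights and to de Rham lattices.

The field $K$ may have characteristic $0$ or $p$. All the invariants above are unchanged on passing to the completion of a strict henselization, so the results apply over any discretely valued field with perfect residue field of characteristic $p$.

\tableofcontents

\section{Conductors}\label{cond}

Let $\pi$ be a uniformizer of $R$, and let $v$ be the valuation on an algebraic closure of $K$ with $v(\pi)=1$. By an \emph{extension} we mean a finite separable extension inside a fixed separable closure; it is totally ramified. For an extension $F$ we write $\cO_F$ for its valuation ring, $v_F=[F:K]v$ for its normalized valuation, and $\Gamma_F$ for its absolute Galois group. The letter $d$ always denotes a positive integer prime to $p$, and $K(d)=K(\pi^{1/d})$ is the unique extension of degree $d$.

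Fix a semiabelian variety $G$ of dimension $g$ over $K$. Let $\cG_F$ be the N\'eron lft-model of $G_F$ \cite[Ch.~10]{BLR}, and $\cG_F^0$ its identity component. Put $\Lambda_F=\Lie\cG_F$, and let $u(F)$ be the unipotent rank of the closed fiber of $\cG_F^0$. We abbreviate $u=u(K)$. Let $L$ be the smallest extension with $u(L)=0$; it is the Galois extension cut out by the semisimplification of the Tate module \cite[Exp.~IX]{SGA7}. The formation of $\cG_L^0$ commutes with further extension of $L$.

\begin{definition}
For an extension $F$, put
\[
c(G,F/K)=\frac{\len_{\cO_F}\bigl(\Lambda_F/(\Lambda_K\otimes_R\cO_F)\bigr)}{[F:K]}.
\]
The \emph{base change conductor} is $c(G)=c(G,L/K)$. Its \emph{tame} and \emph{wild} parts are
\[
\ct(G)=\sup_d c(G,K(d)/K),\qquad \cw(G)=c(G)-\ct(G).
\]
\end{definition}

We will use the normalized quantities
\[
\bar c(F)=\frac{c(G_F)}{[F:K]}=c(G)-c(G,F/K),\qquad
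w(F)=\frac{\cw(G_F)}{[F:K]}=\inf_d\bar c(FK(d)).
\]
Both decrease as $F$ grows, and $w$ is unchanged by tame extension.

\begin{lemma}\label{rank}
If $F\subseteq F'$, the image of $(\cG_F^0)_k\to(\cG_{F'}^0)_k$ has dimension at least $g-u(F)$, and $u(F')\le u(F)$.
\end{lemma}

\begin{proof}
For a prime $\ell\ne p$, the $\ell$-torsion points of the closed fibers lift uniquely to $\ell$-torsion points of $G$. The map is therefore injective on $\ell$-torsion, and the reduced identity component of its kernel is unipotent. So the maximal semiabelian quotient of the image has dimension $g-u(F)$.
\end{proof}

Next we recall some ramification theory \cite[Ch.~IV]{Serre}. Let $\Gamma_K^s$ be the upper numbering filtration, and $\Gamma_K^{s+}$ the closure of $\bigcup_{s'>s}\Gamma_K^{s'}$. For an extension $F$, let $\beta(F/K)$ be the least $s\ge0$ with $\Gamma_K^{s+}\subseteq\Gamma_F$. It vanishes exactly when $F/K$ is tame, and it is unchanged on passing to the Galois closure. The Herbrand function $\psi_{F/K}$ is increasing and piecewise linear with slopes at most $[F:K]$. It is transitive in towers, and it equals $s\mapsto[F:K]s$ when $F/K$ is tame. Moreover $\Gamma_K^s\cap\Gamma_F=\Gamma_F^{\psi_{F/K}(s)}$, so
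\begin{equation}\label{break}
\beta(FF'/F)\le\psi_{F/K}\bigl(\beta(F'/K)\bigr).
\end{equation}
Suppose that $F/K$ is Galois and wild, with uniformizer $\varpi$. Put $i(\sigma)=v_F(\sigma\varpi-\varpi)$, and let $l+1$ be the largest value of $i(\sigma)$ for $\sigma\neq1$. Then \cite[IV, \S3, Lemma 3]{Serre}
\begin{equation}\label{herb}
\sum_{\sigma\in\Gal(F/K)}\min\bigl(i(\sigma),l+1\bigr)=[F:K]\bigl(1+\beta(F/K)\bigr).
\end{equation}

Put $\beta(G)=\beta(L/K)$. For $s\ge0$ let $L_s$ be the subfield of $L$ fixed by $\Gamma_K^{s+}$, and put $u_s=u(L_s)$. Then $s\mapsto u_s$ is a nonincreasing, right continuous step function. It is at most $u$, and it vanishes for $s\ge\beta(G)$.

If $G=A$ is an abelian variety, let $V$ be its rational $\ell$-adic Tate module. For $F\subseteq L$, Grothendieck's description of $V$ \cite[Exp.~IX, \S\S2--4]{SGA7} shows that the $\Gamma_F$-invariants have codimension $2u(F)+t(F)$ in $V$, where $t(F)$ is the toric rank, and codimension $2u(F)$ in the semisimplification $V^{\mathrm{ss}}$. Therefore
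\begin{equation}\label{sw}
\Sw(A)=\int_0^\infty\codim\,(V^{\mathrm{ss}})^{\Gamma_K^{s+}}\,ds=2\int_0^\infty u_s\,ds,
\end{equation}
and $\Art(A)=2u+t(K)+\Sw(A)$.

\section{Tame base change}\label{tame}

The numbers $j_i$ below are Edixhoven's jumps \cite{Ed}, \cite{HN}. Their construction places them in $[0,1]$. We need to know that they are strictly less than $1$, so we recall the construction in enough detail to prove this. We write $\{x\}$ for the fractional part of $x$.

\begin{proposition}\label{jumps}
There are real numbers $0\le j_1\le\dots\le j_g<1$, of which at most $u$ are nonzero, such that for every $d$
\[
\ct(G_{K(d)})=\sum_{i=1}^g\{d\,j_i\}.
\]
In particular $\ct(G)\le u$.
\end{proposition}

\begin{proof}
Put $\varpi=\pi^{1/d}$. The model $\cG_K$ is the fixed locus of $\mu_d=\Gal(K(d)/K)$ on the Weil restriction of $\cG_{K(d)}$ (\cite[Theorem 4.2]{Ed}, \cite[\S4]{HN}). Choose coordinates $y_1,\dots,y_g$ on the formal group of $\cG_{K(d)}$ that are eigenvectors for $\mu_d$. Say $y_i$ transforms like $\varpi^{a_i(d)}$, where $0\le a_1(d)\le\dots\le a_g(d)<d$. Then the functions
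\[
x_i=\varpi^{-a_i(d)}y_i
\]
are coordinates on the formal group of $\cG_K$, and $c(G,K(d)/K)=\sum a_i(d)/d$. The image of $(\cG^0_K)_k$ in $(\cG_{K(d)})_k$ is fixed by $\mu_d$, so by Lemma \ref{rank} at most $u$ of the $a_i(d)$ are nonzero.

Apply the same description to $K(dd')/K(d)$. It shows that $a_i(d)=\lfloor a_i(dd')/d'\rfloor$, and that the exponents attached to $K(dd')/K(d)$ are the remainders $a_i(dd')-d'a_i(d)$. Thus $j_i=\sup_d a_i(d)/d$ satisfies
\[
a_i(d)\le d\,j_i\le a_i(d)+1,
\]
we have $\ct(G)=\sum j_i$, and the jumps of $G_{K(d)}$ are the numbers $dj_i-a_i(d)$. It now suffices to prove that $j_g<1$, since the same statement for $G_{K(d)}$ gives $dj_i-a_i(d)=\{dj_i\}$.

Put $\cB=\cG_L^0$, and let $X$ be the schematic closure of $G$ in $\Res_{\cO_L/R}\cB$. We claim that there is an $n\geq2$ such that \emph{every $R[T]/(T^n)$-point of $X$ that is the identity at $T=0$ has its tangent vector in $\Lambda_K$}.

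By \cite[\S7.1]{BLR} there is a finite sequence $X_m\to\dots\to X_0=X$ of flat group schemes with $X_m$ smooth. Here $X_{i+1}$ is the dilatation of $X_i$ along the Zariski closure $C_i$ of the image of $X_i(R)$ in $X_i(k)$. Since $X_m$ maps to $\cG_K$, it is enough to find, for each $i$, an integer $M$ with the following property: every $R[T]/(T^{Mn'})$-point $\phi$ of $X_i$ lifts to $X_{i+1}$ modulo $T^{n'}$.

By Greenberg's theorem \cite{Gr}, for some $\nu$ all points of $X_i(R/\pi^\nu)$ reduce into $C_i$. The ideal of $C_i$ therefore generates a nilpotent ideal on the Greenberg scheme of $X_i$ of level $\nu$. Let $M$ be an exponent that kills this ideal. Sending $T$ to its multiplicative lift turns $\phi$ into a $k[T]/(T^{Mn'})$-point of the Greenberg scheme, lying above $\phi\bmod\pi$. Hence $h(\phi)^M=0$ in $k[T]/(T^{Mn'})$ for every local equation $h$ of $C_i$. So $\phi$ factors through $C_i$ modulo $(\pi,T^{n'})$. As $R[T]/(T^{n'})$ is flat over $R$, this gives the desired lift, and the claim is proved.

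Suppose now that $j_g=1$, so that $a_g(d)=d-1$ for all $d$. Take $d>n[L:K]$, and let $\xi(T)$ be the formal curve in $G$ given by $x_g=T$ and $x_i=0$ for $i<g$. Then $\xi(T/\varpi^{d-1})$ is a formal curve in $\cG_{K(d)}$, hence in $\cB\otimes\cO_{LK(d)}$. So if $z$ is a coordinate on the formal group of $\cB$ and $z(\xi(T))=\sum b_mT^m$, we have $b_m\in L$ and $v(b_m)\ge m-m/d$. For $m<n$ this forces $v(b_m)\ge m$, because $v(b_m)\in[L:K]^{-1}\Z$. Thus $\xi(T/\pi)$ defines an $R[T]/(T^n)$-point of $\Res_{\cO_L/R}\cB$, and by flatness a point of $X$. Its tangent vector $\pi^{-1}\partial/\partial x_g$ is not in $\Lambda_K$, which contradicts the claim.
\end{proof}

\begin{corollary}\label{half}
We have $\inf_d\ct(G_{K(d)})\le u/2$.
\end{corollary}

\begin{proof}
Let $\varepsilon>0$ be smaller than $j_i$ and $1-j_i$ for every nonzero $j_i$. By Dirichlet's theorem there is an $m\ge1$ such that each $pm\,j_i$ is within $\varepsilon$ of an integer. For $d=pm-1$ and $j_i\ne0$ we get $\{dj_i\}\le1-j_i+\varepsilon$. Hence $\ct(G)+\ct(G_{K(d)})\le u(1+\varepsilon)$, and one of the two terms is at most $u(1+\varepsilon)/2$.
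\end{proof}

\section{Jets and semicontinuity}\label{jets}

Let $B$ be an $R$-algebra of finite length and $Y$ a $B$-scheme of finite type. We regard $Y(B)$ as the set of $k$-points of the perfect Greenberg scheme, whose points in a perfect $k$-algebra $S$ are $Y(B\otimes_{W(k)}W(S))$. This is the perfection of a $k$-scheme of finite type, and we use only its Zariski topology.

Fix an extension $F$ with valuation ring $\cO$ and uniformizer $\varpi$. For an $\cO$-scheme $Y$ of finite type put $Y_n=Y(\cO/\varpi^n)$. Let $Y\subseteq\Aff^{g+r}_{\cO}$ be defined by equations $f_1,\dots,f_r$ whose Jacobian matrix $J$ has rank $r$ at every point of the generic fiber $Y_F$. There is a nowhere vanishing $g$-form $\omega_Y$ on $Y_F$ determined by
\[
\omega_Y\wedge df_1\wedge\dots\wedge df_r=dx_1\wedge\dots\wedge dx_{g+r}.
\]
The next lemma is a form of the change of variables formula of Denef--Loeser \cite{DL} and Sebag \cite{Seb}. We include a proof because we need a statement about local dimensions.

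\begin{lemma}\label{cov}
Let $U$ be a smooth separated $\cO$-scheme of finite type with irreducible closed fiber, and let $h\colon U\to Y$ be a morphism that is an open immersion on generic fibers. Let $a$ be the order of $h^*\omega_Y$ along the closed fiber. Put $m=\lceil n/2\rceil$, and let $E_n$ be the set of points of $Y_n$ that are congruent modulo $\varpi^m$ to a point of $h(U(\cO))$. Then for all large $n$:
\begin{enumerate}
\item $E_n$ is constructible of dimension $gn-a$;
\item $Y_n$ has dimension at least $gn-a$ at each point of $h(U_n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $b$ such that $\varpi^b$ lies in the ideal generated by the $f_i$ and the $r\times r$ minors of $J$. We may also assume that $\varpi^b$ kills the ideal of the diagonal in $U\times_YU$, since that ideal vanishes on the generic fiber. Take $n>4b$. For $y\in Y(\cO)$ let $\delta(y)\le b$ be the least valuation of an $r\times r$ minor of $J(y)$. It depends only on $y\bmod\varpi^m$. The set $E_n$ is the image in $Y_n$ of
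\[
Z=\{(x,y)\in U_n\times Y_n:\ y\equiv h(x)\bmod\varpi^m\}.
\]
We compute the fibers of the two projections. Let $x\in U(\cO)$ and $\delta=\delta(h(x))$.

The fiber of $Z\to U_n$ over $x$ consists of the points $h(x)+\varpi^mt$ with $J(h(x))\,t\equiv0\bmod\varpi^{n-m}$. It is irreducible of dimension $g(n-m)+\delta$.

The fiber of $Z\to Y_n$ over a point congruent to $h(x)$ consists of the $x'\in U_n$ with $h(x')\equiv h(x)\bmod\varpi^m$. By the choice of $b$, such a point satisfies $x'\equiv x\bmod\varpi^{m-b}$. Write $x'=x+\varpi^{m-b}t$ in \'etale coordinates. Since $m\ge2b$, the condition becomes $dh_x(t)\equiv0\bmod\varpi^b$. The elementary divisors of $dh_x\colon\cO^g\to\cO^{g+r}$ have valuation at most $b$, because $\varpi^b$ kills $\Omega^1_{U/Y}$. Their sum is the least valuation of a $g\times g$ minor of $dh_x$. Now $dx_{i_1}\wedge\dots\wedge dx_{i_g}$ is, up to sign, $\omega_Y$ times the complementary minor of $J$, and $\varpi^{-a}h^*\omega_Y$ generates $\Omega^g_{U/\cO}$ along the closed fiber. So the sum is $\delta+a$, and the fiber has dimension $g(n-m)+\delta+a$.

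It follows that each stratum of $U_n$ on which $\delta$ is constant gives rise to a piece of $E_n$ whose dimension is that of the stratum minus $a$. Since $U_n$ is irreducible of dimension $gn$, this proves (1).

For (2), let $\delta_0$ be the value of $\delta$ on the dense stratum. Some irreducible component $Z_0$ of $Z$ dominates $U_n$ and has dimension $gn+g(n-m)+\delta_0$. As the fibers of $Z\to U_n$ are irreducible, $Z_0$ contains the whole fiber over a general point. It therefore contains the graph of $h$. The closure of the image of $Z_0$ in $Y_n$ is irreducible, has dimension $gn-a$, and contains $h(U_n)$.
\end{proof}

Let $\omega$ be a nonzero invariant $g$-form on $G$, and let $\ord_F\omega$ be its order along the closed fiber of $\cG_F$, measured by $v_F$. The order is the same on all components. From the definitions,
\begin{equation}\label{ord}
\ord_F\omega=[F:K]\bigl(\ord_K\omega-c(G)\bigr)+c(G_F).
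\end{equation}

\begin{lemma}\label{model}
Let $F_1,\dots,F_m$ be extensions of $K$. There are an affine $R$-scheme $Y$ of finite type, a point $e\in Y(R)$, and a nonzero invariant $g$-form $\omega$ on $G$ with the following properties.
\begin{enumerate}
\item For every extension $F$ and all large $M$,
\[
\dim Y(\cO_F/\pi^M)\le gM[F:K]-\ord_F\omega .
\]
\item For $F\in\{F_1,\dots,F_m\}$ and all large $M$, the local dimension of $Y(\cO_F/\pi^M)$ at $e$ is equal to this bound.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F'$ be a Galois extension of $K$ containing all the $F_i$. Choose an affine open neighborhood of the identity section in $\cG^0_{F'}$, and let $W$ be the intersection of its Galois conjugates. Then $W$ is affine, and its generic fiber descends to an affine open subscheme $G^\circ\subseteq G$ containing the identity.

We present $G^\circ$ as a complete intersection. Embed it in $\Aff^n_K$. Its cotangent bundle is trivial, so its conormal bundle in $\Aff_K^{n+g}$ is free. Let $I$ be its ideal in $\Aff_K^{n+g}$, and let $f_1,\dots,f_n\in I$ lift a basis of $I/I^2$. After multiplying $f_1$ by a lift of a suitable unit on $G^\circ$, we may assume that the $g$-form defined by these equations is invariant. By Nakayama's lemma there is a polynomial $\theta\equiv1\bmod I$ with $\theta I\subseteq(f_1,\dots,f_n)$. Adjoin a variable $x_0$ and the equation $x_0\theta-1$. The resulting equations cut out exactly $G^\circ$, and they define the same form up to sign.

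Now multiply the coordinates by powers of $\pi$ so that they become regular on $W$. Then multiply the equations by powers of $\pi$ so that they have coefficients in $R$. This defines $Y$, with $Y_K=G^\circ$. The form $\omega=\omega_Y$ is invariant, and the identity gives a point $e\in Y(R)$.

For (1), put $n=M[F:K]$ and $\cO=\cO_F$, and let $b$ be such that $\varpi^b$ lies in the ideal generated by the equations and the maximal minors of their Jacobian matrix. By Newton's lemma, for $n>2b$ every point of $Y(\cO/\varpi^n)$ is congruent modulo $\varpi^{n-b}$ to a point of $Y(\cO)$. By N\'eron smoothening \cite[\S3.1]{BLR}, there are finitely many morphisms $U\to Y_{\cO}$ as in Lemma \ref{cov} through which all points of $Y(\cO)$ factor. So for large $n$ the corresponding sets $E_n$ cover $Y(\cO/\varpi^n)$. Each $U$ maps to $\cG_F$ by the N\'eron mapping property, so $\omega$ has order at least $\ord_F\omega$ along its closed fiber. Now apply Lemma \ref{cov}(1).

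For (2), the preimage of $W$ in $\cG_F^0\otimes\cO_{F'}$ is stable under $\Gal(F'/F)$. It therefore descends to an open neighborhood $U$ of the identity section in $\cG^0_F$. The coordinates are regular on $U$, as one can check after the faithfully flat base change to $\cO_{F'}$. Thus $U$ maps to $Y_{\cO}$, and Lemma \ref{cov}(2) applies with $a=\ord_F\omega$.
\end{proof}

For $\tau\in k$, let $[\tau]\in R$ be its multiplicative representative.

\begin{theorem}\label{semi}
Let $P\in R[\tau,z]$ be monic in $z$, and put $R_\tau=R[z]/(P([\tau],z))$ for $\tau\in k$. Suppose that there are extensions $F_0,F_1,\dots,F_m$ of $K$ and $R$-algebra isomorphisms
\[
R_0\simeq\cO_{F_0},\qquad R_\tau\simeq\cO_{F_1}\times\dots\times\cO_{F_m}\quad\text{for all }\tau\ne0.
\]
Then $c(G_{F_0})\le c(G_{F_1})+\dots+c(G_{F_m})$.
\end{theorem}

\begin{proof}
Let $N$ be the degree of $P$ in $z$. Take $Y$, $e$ and $\omega$ as in Lemma \ref{model}, and let $M$ be large for each of $F_0,\dots,F_m$. Write elements of $R_\tau/\pi^M$ in the basis $1,z,\dots,z^{N-1}$. The pairs $(\tau,y)$ with $y\in Y(R_\tau/\pi^M)$ then form a closed subset of a perfect affine space over the $\tau$-line, and $e$ defines a section.

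For $\tau\neq0$ the fiber is $\prod_{i\geq1}Y(\cO_{F_i}/\pi^M)$. Its dimension at $e$ is $gMN-\sum_{i\ge1}\ord_{F_i}\omega$. The local dimension of the fibers is upper semicontinuous \cite[13.1.3]{EGA}, so the fiber over $0$ has at least this dimension at $e$. On the other hand, that fiber has dimension at most $gMN-\ord_{F_0}\omega$. Hence
\[
\ord_{F_0}\omega\le\sum_{i\ge1}\ord_{F_i}\omega .
\]
Since $[F_0:K]=N=\sum_{i\ge1}[F_i:K]$, the theorem follows from \eqref{ord}.
\end{proof}

\section{Comparison with the Swan conductor}\label{swan}

We now degenerate a wild extension to a tame one.

\begin{proposition}\label{key}
For every extension $F$ of $K$,
\[
w(K)-w(F)\le\beta(F/K)\,\ct(G).
\]
\end{proposition}

\begin{proof}
Put $\beta=\beta(F/K)$. If $\beta=0$ then $w(F)=w(K)$, so assume that $\beta>0$. We may replace $F$ by its Galois closure. Its degree $q$ is divisible by $p$. Let $f$ be the minimal polynomial of a uniformizer of $F$. Choose $N$ prime to $p$ with
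\[
q(1+\beta)<N\le q(1+\beta)+2,
\]
and consider $P=z^N+f(\tau z)$.

For $\tau=0$ this is an Eisenstein polynomial of degree prime to $p$, so $R_0\simeq\cO_{K(N)}$. For $\tau\ne0$, its reduction modulo $\pi$ is $z^q(z^{N-q}+\tau^q)$, and $N-q$ is prime to $p$. By Hensel's lemma,
\[
R_\tau\simeq R[z]/(P_1)\times R^{N-q},
\]
where $P_1$ is monic and congruent to $z^q$ modulo $\pi$. As $P([\tau],0)=f(0)$ has valuation $1$, the polynomial $P_1$ is Eisenstein.

Let $z_0$ be a root of $P_1$, and put $y=[\tau]z_0$. Then $v(f(y))=v(z_0^N)=N/q>1+\beta$. If $\varpi$ is a root of $f$ nearest to $y$, then
\[
v(f(y))=\sum_{\sigma\in\Gal(F/K)}\min\bigl(v(\sigma\varpi-\varpi),\,v(y-\varpi)\bigr).
\]
Comparing with \eqref{herb}, we see that $v(y-\varpi)>v(\sigma\varpi-\varpi)$ for all $\sigma\ne1$. Krasner's lemma gives $F\subseteq K(z_0)$, and the degrees are equal. Hence $R_\tau\simeq\cO_F\times R^{N-q}$ for all $\tau\ne0$.

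Theorem \ref{semi} now gives
\[
N\cw(G)\le c(G_{K(N)})\le q\,\bar c(F)+(N-q)\,c(G).
\]
Rearranging, we obtain
\[
c(G)-\bar c(F)\le\frac Nq\,\ct(G)\le\Bigl(1+\beta+\frac2q\Bigr)\ct(G).
\]
Finally, replace $F$ by $FK(d)$, which does not change $\beta$, and let $d$ grow through a cofinal sequence. Then $q\to\infty$ and $\bar c(FK(d))\to w(F)$. We conclude that $c(G)-w(F)\le(1+\beta)\ct(G)$, which is the assertion.
\end{proof}

\begin{corollary}\label{step}
For extensions $F\subseteq F'$ of $K$,
\[
w(F)-w(F')\le\frac{u(F)}2\cdot\frac{\beta(F'/F)}{[F:K]}.
\]
\end{corollary}

\begin{proof}
Replacing $K$ by $F$ multiplies both sides by $[F:K]$, so we may assume that $F=K$. Apply Proposition \ref{key} to $G_{K(d)}$ and the extension $F'K(d)/K(d)$. By \eqref{break},
\[
d\,\bigl(w(K)-w(F')\bigr)\le d\,\beta(F'/K)\,\ct(G_{K(d)}).
\]
Now divide by $d$ and use Corollary \ref{half}.
\end{proof}

We will apply this to successive layers of the ramification filtration. To avoid counting any layer twice, we need extensions that absorb nearly all of the ramification up to a given level.

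\begin{lemma}\label{absorb}
For $s>0$ and $\varepsilon>0$ there is an extension $F$ with $\beta(F/K)\le s$ and $\psi_{F/K}(s)\le\varepsilon[F:K]$. The second inequality then holds for every larger extension as well.
\end{lemma}

\begin{proof}
Put $\rho(F)=\psi_{F/K}(s)/[F:K]$. This decreases as $F$ grows, and it is unchanged by tame extension. Suppose that $\beta(F/K)\le s$. Put $x=\psi_{F/K}(s)$ and $\mu=\min(x,v_F(p))$, where $v_F(p)=\infty$ in equal characteristic. After a tame extension of $F$ we may assume that $\mu\ge4$. There is then an integer $l$ prime to $p$ with $\mu/2\le l\le\mu$.

Let $\varpi$ be a uniformizer of $F$. Since $l<p\,v_F(p)/(p-1)$, the equation $y^p-y=\varpi^{-l}$ defines a cyclic extension $F'/F$ of degree $p$ with break $l$ \cite[III, (2.5)]{FV}. As $\Gamma_K^{s+}=\Gamma_F^{x+}$ and $l\le x$, we have $\beta(F'/K)\le s$. Moreover $\psi_{F'/K}(s)=l+p(x-l)$, so
\[
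\rho(F')=\rho(F)-\Bigl(1-\frac1p\Bigr)\frac l{[F:K]}\le\rho(F)-\frac14\min\bigl(\rho(F),v(p)\bigr).
\]
Starting from $F=K$ and iterating, we make $\rho$ tend to $0$.
\end{proof}

\begin{theorem}\label{upper}
Let $G$ be a semiabelian variety over $K$. For every extension $F$,
\[
c(G,F/K)\le\ct(G)+\frac12\int_0^{\beta(F/K)}u_s\,ds .
\]
In particular, for every abelian variety $A$ over $K$,
\[
\cw(A)\le\tfrac14\Sw(A)\qquad\text{and}\qquad c(A)\le u+\tfrac14\Sw(A)\le\tfrac12\Art(A).
\]
\end{theorem}

\begin{proof}
Put $\beta=\beta(F/K)$. Since
\[
c(G,F/K)=c(G)-\bar c(F)\le\ct(G)+w(K)-w(F),
\]
it suffices to bound $w(K)-w(F)$, and we may assume that $\beta>0$. Choose $0=s_0<s_1<\dots<s_r=\beta$ such that $u_s$ is constant on each interval $[s_i,s_{i+1})$, and fix $\varepsilon>0$. Taking composita with the fields of Lemma \ref{absorb}, we find extensions $L_0=F_0\subseteq F_1\subseteq\dots\subseteq F_r$ such that $F\subseteq F_r$ and
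\[
L_{s_i}\subseteq F_i,\qquad\beta(F_i/K)\le s_i,\qquad\psi_{F_i/K}(s_i)\le\varepsilon[F_i:K].
\]
By \eqref{break} and the bound on the slopes of the Herbrand function,
\[
\beta(F_{i+1}/F_i)\le\psi_{F_i/K}(s_{i+1})\le[F_i:K]\,(\varepsilon+s_{i+1}-s_i).
\]
Also $u(F_i)\le u_{s_i}$ by Lemma \ref{rank}. So Corollary \ref{step} gives
\[
w(F_i)-w(F_{i+1})\le\tfrac12\,u_{s_i}\,(\varepsilon+s_{i+1}-s_i).
\]
We have $w(F_0)=w(K)$ because $F_0$ is tame, and $w(F_r)\le w(F)$. Summing over $i$ and letting $\varepsilon\to0$, we obtain
\[
w(K)-w(F)\le\frac12\int_0^\beta u_s\,ds .
\]
For the statements about $A$, take $F=L$ and use \eqref{sw} and Proposition \ref{jumps}.
\end{proof}

\begin{remark}
Proposition \ref{key} with $F=L$ says that
\begin{equation}\label{tamecontrols}
c(G)\le\bigl(1+\beta(G)\bigr)\,\ct(G).
\end{equation}
Thus $G$ has semiabelian reduction as soon as the formation of $\cG^0_K$ commutes with all \emph{tame} extensions.
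\end{remark}

\begin{example}\label{sharp}
Let $F/K$ be Galois of $p$-power degree $q$, and let $\delta$ be the valuation of its discriminant. Let $E$ be an elliptic curve over $K$ with good reduction, and put $A=\Res_{F/K}E_F$. The inclusion $\Lambda_K\otimes\cO_F\subseteq\Lambda_F$ is isomorphic to $\cO_F\otimes_R\cO_F\subseteq\cO_F^{\,q}$, so $c(A)=\delta/2$. We have $u=q-1$ and $\Sw(A)=2(\delta-q+1)$, and hence $c(A)=\frac12u+\frac14\Sw(A)$. Passing to $K(d)$ preserves $u$ and multiplies the Swan conductor by $d$. Therefore $\cw(A)=\frac14\Sw(A)$, and the constant $\frac14$ is optimal for every $p$.
\end{example}

\begin{example}\label{super}
Let $p=2$ and $K=k((\pi))$, and let $m>0$ be odd. Consider the elliptic curves
\[
E\colon y^2+y=x^3+\pi^{-m},\qquad E'\colon y^2+xy=x^3+\pi^{-m}x^2+1 .
\]
They are twists, by the same quadratic character, of a supersingular and an ordinary constant curve. So they have isomorphic $\ell$-adic representations, with $\beta=m$ and $\Sw=2m$. Clearing denominators minimally gives minimal Weierstrass equations, from which $c(E)=\lceil m/6\rceil$ and $c(E')=(m+1)/2$. Hence $\cw(E)=\frac1{12}\Sw$ and $\cw(E')=\frac14\Sw$. Equality holds in \eqref{tamecontrols} for $E'$, and for $E$ when $m\equiv5\bmod6$.
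\end{example}

\section{A lower bound}\label{low}

In this section $G=A$ is an abelian variety. We put $\cB=\cG_L^0$ and $\Gamma=\Gal(L/K)$. The group $\Gamma$ acts semilinearly on $\cB$. Its action on the semiabelian variety $\cB_k$ is faithful, because an element acting trivially on $\cB_k$ acts trivially on $V^{\mathrm{ss}}$.

\begin{theorem}\label{lower}
If $A$ is wildly ramified, then $c(A)\ge\frac19(1+\beta(A))$. For every $A$,
\[
\cw(A)\ge\tfrac19\,\beta(A)\qquad\text{and}\qquad\Sw(A)\le18\,u\,\cw(A).
\]
In particular, $\cw(A)=0$ if and only if $A$ is tamely ramified.
\end{theorem}

\begin{proof}
We have $\beta(A_{K(d)})=d\beta(A)$, and $\Sw(A)\le2u\beta(A)$ by \eqref{sw}. So the remaining statements follow from the first, applied to each $A_{K(d)}$. Assume then that $\beta=\beta(A)>0$. Put $e=[L:K]$, and let $\varpi$ be a uniformizer of $L$. Let $H$ be the last nontrivial ramification group of $\Gamma$. It is an elementary abelian $p$-group, on whose nontrivial elements $i(\sigma)$ takes its maximal value $l+1$.

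\emph{Step 1: a quotient of $\cB_k$.} Some nontrivial simple factor of $\Q[H]$ acts nontrivially on $\cB_k$ up to isogeny. Divide $\cB_k$ by the image of a multiple of the complementary idempotent. This gives a smooth $H$-equivariant surjection $\cB_k\to C$ onto a semiabelian variety of dimension $a>0$. A subgroup $H'\subset H$ of index $p$ acts trivially on $C$, and an element $\sigma_0\in H\setminus H'$ satisfies $1+\sigma_0+\dots+\sigma_0^{p-1}=0$ on $C$. Since $(\sigma_0-1)^{p-1}$ is $p$ times a unit in $\Z[\zeta_p]$, the group scheme $C^{\sigma_0}=\ker(\sigma_0-1)$ has order at most $p^{2a/(p-1)}$.

Let $\mathfrak m$ be the maximal ideal of the completed local ring of $C$ at the identity. Define
\[
(\kappa,n)=\begin{cases}(1,4)&\text{if }p=2,\\(1,3)&\text{if }p=3,\\\bigl((p-3)/2,\,1\bigr)&\text{if }p\ge5.\end{cases}
\]
In each case $\kappa/(pn)\ge\frac19$. We claim that if $Q\in k[X]$ has degree exactly $\kappa$ and $Q(1)=0$, then there is an $f\in\mathfrak m$ with $Q(\sigma_0)f\notin\mathfrak m^{n+1}$.

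Suppose that $p\ge5$. The number of Jordan blocks of $\sigma_0$ on $\mathfrak m/\mathfrak m^2$ is $\dim\Lie C^{\sigma_0}\le2a/(p-1)$. So some block has size at least $(p-1)/2>\kappa$, and $Q(\sigma_0)$ is nonzero on $\mathfrak m/\mathfrak m^2$.

Suppose that $p\le3$, so $Q$ is a nonzero multiple of $X-1$. If $f_1,\dots,f_a$ are local coordinates, the $a$ elements $(\sigma_0-1)f_i$ generate the ideal of $C^{\sigma_0}$ at the identity. If they all lay in $\mathfrak m^{n+1}$, this ideal would have colength at least $(n+1)^a$. But $n^a=p^{2a/(p-1)}$, so this is impossible. The claim is proved.

\emph{Step 2: a divided difference.} Choose representatives $\gamma$ for $\Gamma/H$, including $\gamma=1$. Let $S$ be the union of the sets $\gamma\sigma_0^jH'$ for $0\le j<\kappa$, together with the single element $\sigma_0^\kappa$. Put
\[
\Delta=\sum_{\sigma\in S}D_\sigma^{-1}\sigma,\qquad D_\sigma=\prod_{\sigma'\in S\setminus\{\sigma\}}(\sigma\varpi-\sigma'\varpi).
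\]
Divided differences of a polynomial over $R$ at integral points are integral, and $\cO_L=R[\varpi]$. Hence $\Delta(\cO_L)\subseteq\cO_L$. Also $\Delta(1)=0$.

The function $i$ is constant on each nontrivial coset of $H$, with value at most $l$. The set $S$ contains $\kappa|H|/p$ elements of each coset, and one extra element of $H$. So for $\sigma\in S\cap H$, formula \eqref{herb} gives
\[
v_L(D_\sigma)=\frac\kappa p\Bigl(\sum_{\gamma\notin H}i(\gamma)+|H|(l+1)\Bigr)=\frac\kappa p\,e\,(1+\beta).
\]
Call this integer $\lambda$. For $\sigma\in S\setminus H$, one term $l+1$ is replaced by a term that is at most $l$, so $v_L(D_\sigma)<\lambda$.

The operator $\Theta=\varpi^\lambda\Delta$ therefore has coefficients in $\cO_L$, and $\Theta(\cO_L)\subseteq\varpi^\lambda\cO_L$. Its reduction modulo $\varpi$ lies in $k[H]$, with support exactly $S\cap H$. The image of this reduction in $k[H/H']$ is $Q(\sigma_0)$, for a polynomial $Q$ of degree exactly $\kappa$ with $Q(1)=0$.

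Let $\cO_L[[x]]$ and $R[[y]]$ be the coordinate rings of the formal groups of $\cB$ and $\cG_K$, each in $g$ variables. The base change map $h\colon\cG_K^0\otimes\cO_L\to\cB$ induces a $\Gamma$-equivariant map $h^*\colon\cO_L[[x]]\to\cO_L[[y]]$, where $\Gamma$ acts on the target through the coefficients. Take $f$ as in Step 1, pull it back to $\cB_k$, and lift it to $\tilde f\in\cO_L[[x]]$. Put $\Phi=\Theta\tilde f$. Since $\cB_k\to C$ is smooth, $\Phi$ has a unit coefficient in some degree at most $n$. On the other hand,
\begin{equation}\label{div}
h^*\Phi=\Theta(h^*\tilde f)\in\varpi^\lambda\cO_L[[y]].
\end{equation}

\emph{Step 3: a ball inside the N\'eron model.} Put $m=e\,c(A)$, the colength of $\Lie(h)$. Starting from $\cB_0=\cB$, let $\cB_{j+1}$ be the dilatation of $\cB_j$ along the reduced image of $(\cG_K^0)_k$, for as long as this image has positive codimension. Each $\cB_j$ is a smooth group scheme through which $h$ factors, and each step lowers the colength on Lie algebras by that codimension. So the process stops at some $\cB_j$ with $j\le m$. At that point $\cG_K^0\otimes\cO_L\to\cB_j$ is quasi-finite and birational, hence an open immersion by Zariski's main theorem.

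By induction on $j$, the $j$-fold dilatation of $\cB$ along the identity maps to $\cB_j$. On formal groups, this says that the substitution $x=\varpi^mt$ factors through $h$. By \eqref{div}, we get $\Phi(\varpi^mt)\in\varpi^\lambda\cO_L[[t]]$. Since $\Phi$ has a unit coefficient in degree at most $n$, it follows that $mn\ge\lambda$. Thus
\[
c(A)=\frac me\ge\frac\kappa{pn}(1+\beta)\ge\frac{1+\beta}9.\qedhere
\]
\end{proof}

\begin{remark}
By Example \ref{super}, the constant $\frac19$ cannot be raised above $\frac16$. We do not know whether the factor $u$ can be removed from the inequality $\Sw(A)\le18\,u\,\cw(A)$ at the cost of a larger absolute constant. Nor do we claim that the coefficient of $u$ in \eqref{main2} is optimal.
\end{remark}

\section{Heights and de Rham lattices}\label{appl}

Let $A$ be an abelian variety over a number field $E$, with conductor $\mathfrak f_A$. Let $h(A)$ and $h_{\mathrm{st}}(A)$ be its Faltings height and stable Faltings height, normalized by the degree of the ground field. For a prime $\mathfrak p$ of $E$, let $u_{\mathfrak p}$ and $\Sw_{\mathfrak p}$ be the unipotent rank and the Swan conductor at $\mathfrak p$.

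\begin{corollary}\label{height}
For every abelian variety $A$ over a number field $E$,
\[
0\le[E:\Q]\bigl(h(A)-h_{\mathrm{st}}(A)\bigr)\le\sum_{\mathfrak p}\Bigl(u_{\mathfrak p}+\frac{\Sw_{\mathfrak p}}4\Bigr)\log N\mathfrak p\le\frac12\log N\mathfrak f_A .
\]
\end{corollary}

\begin{proof}
The archimedean contributions to the two heights agree, so
\[
[E:\Q]\bigl(h(A)-h_{\mathrm{st}}(A)\bigr)=\sum_{\mathfrak p}c(A_{E_{\mathfrak p}})\log N\mathfrak p
\]
(see \cite[\S1]{Lu}). Apply Theorem \ref{upper} at each prime.
\end{proof}

Thus a Szpiro-type bound $[E:\Q]\,h_{\mathrm{st}}(A)\le C\log N\mathfrak f_A+C'$ implies the same bound for $h(A)$, with $C$ replaced by $C+\frac12$ and with $C'$ unchanged. The loss in \cite{Lu} depends on both $\dim A$ and $[E:\Q]$.

We finish with the question from which we started. Let $X_K$ be a smooth, proper, geometrically connected curve over $K$, and let $F$ be an extension of $K$. Suppose that $X_K$ and $X_F$ have \emph{admissible} models $X$ and $X'$ in the sense of \cite{Cais}; that is, normal proper models that are cohomologically flat and have rational singularities. Let
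\[
H=\mathbf H^1(X,\cO_X\to\omega_{X/R})\otimes_R\cO_F,\qquad H'=\mathbf H^1(X',\cO_{X'}\to\omega_{X'/\cO_F})
\]
be the two resulting canonical lattices in $H^1_{\mathrm{dR}}(X_F/F)$. Let $J$ be the Jacobian of $X_K$, and let $u$ and $u_s$ refer to $J$.

\begin{corollary}\label{dR}
Each of $H/(H\cap H')$ and $H'/(H\cap H')$ has $\cO_F$-length at most
\[
[F:K]\Bigl(u+\frac12\int_0^{\beta(F/K)}u_s\,ds\Bigr)\ \le\ [F:K]\Bigl(u+\frac{\Sw(J)}4\Bigr)\ \le\ \frac{[F:K]}2\Art(J).
\]
\end{corollary}

\begin{proof}
The proof of \cite[Theorem 7.1]{Cais} constructs a lattice contained in $H\cap H'$ whose colength in each of $H$ and $H'$ equals the colength of
\[
H^1(X,\cO_X)\otimes_R\cO_F\subseteq H^1(X',\cO_{X'}).
\]
These cohomology groups are torsion-free and are unchanged by resolution of singularities \cite[\S2]{Cais}. For a regular model, the natural map from $H^1(X,\cO_X)$ to the Lie algebra of the N\'eron model of $J$ is generically an isomorphism, and its kernel and cokernel have the same length \cite[Theorem 3.1]{LLR}. In our case it is therefore an isomorphism, and likewise over $F$. So the colength above is $[F:K]\,c(J,F/K)$, and we conclude by Theorem \ref{upper}, Proposition \ref{jumps} and \eqref{sw}.
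\end{proof}

Combining \cite[Theorem 7.1]{Cais} with \cite{LS} gives the bound $[F:K]\Art(J)$, provided that the closed fiber of a regular model is not a multiple fiber. Corollary \ref{dR} halves this bound, divides its wild part by four, and needs no condition on the multiplicities.

\end{document}
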